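\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
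\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{Ricci-DeTurck Flow and the $C^0$-Closedness of Convex Curvature Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this work, we determine which convex curvature conditions with a scalar curvature lower bound survive uniform convergence of metrics. In every dimension $n\geq 3$, all of them do, except for two-sided bounds on the scalar curvature alone. The condition need not be preserved by the Ricci flow. The proof uses Ricci-DeTurck smoothing and a conjugate heat equation, following an idea of Lee--Liu. As an application, we show that lower bounds on the $k$-Ricci, bi-Ricci and intermediate curvatures pass to smooth $C^0$ limits. Our result extends theorems of Gromov, Bamler and Richard.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

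Let $M^n$ be a manifold with a smooth background metric $h$. Hamilton's Ricci flow $\partial_tg=-2\Ric(g)$ becomes strictly parabolic in the gauge of DeTurck \cite{DeT83}, where it reads
\begin{equation}\label{eqn:RDF}
\partial_t g=-2\Ric(g)+\mathcal{L}_Yg,\qquad Y^k=g^{ij}\big(\Gamma_{ij}^k-\tilde\Gamma_{ij}^k\big).
\end{equation}
Here $\Gamma$ and $\tilde\Gamma$ are the Christoffel symbols of $g$ and $h$. Along the Ricci flow, the curvature tensor in an evolving orthonormal frame satisfies $(\partial_t-\Delta)\Rm=Q(\Rm)$, where
\begin{equation}\label{eqn:Q}
Q(K)_{ijkl}=K_{ijpq}K_{klpq}+2K_{ipkq}K_{jplq}-2K_{iplq}K_{jpkq};
\end{equation}
see \cite{Ham86,Bre10}. By Hamilton's maximum principle, a convex curvature condition is preserved by the flow if it is preserved by the ordinary differential equation $\dot K=Q(K)$.

The smoothing effect of \eqref{eqn:RDF} makes it a natural tool for studying curvature at low regularity. Simon \cite{Sim02} and Koch--Lamm \cite{KL12} solved \eqref{eqn:RDF} from data that are only uniformly close to $h$, and Burkhardt-Guim \cite{BG19} used the flow to define scalar curvature lower bounds for continuous metrics. Jiang--Sheng--Zhang \cite{JSZ23} showed that distributional scalar curvature lower bounds are preserved for $W^{1,p}$ metrics with $p>n$. Lee--Liu \cite{LL26} proved this under a Morrey-type condition on the gradient, and Lee--Litzinger--Simon \cite{LLS26} treated the class $L^\infty\cap W^{1,n}$. In these three works the scalar curvature is tested against a solution of the conjugate heat equation, and the errors are controlled by a space-time $L^2$ bound on the curvature.

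Motivated by this method, in the form given in \cite{LL26}, we consider a problem about smooth metrics which goes back to Gromov \cite{Gro91,Gro14}: which curvature conditions are closed under uniform convergence? Let $\cA$ be the space of algebraic curvature tensors on $\R^n$. We call a non-empty, closed, convex and $O(n)$-invariant set $\cC\subset\cA$ a \emph{convex curvature condition}.

\begin{definition}
A convex curvature condition $\cC$ is \emph{$C^0$-closed} if the following holds. Whenever $g_i$ and $g$ are smooth metrics on an $n$-manifold such that $g_i\to g$ and $\dist(\Rm(g_i),\cC)\to0$ locally uniformly, we have $\Rm(g)\in\cC$ at every point.
\end{definition}

Several cases are known. Gromov \cite{Gro14} proved that $\{\scal\geq a\}$ is $C^0$-closed. Bamler \cite{Bam16} gave a Ricci flow proof, and quantitative versions were recently obtained by Mazurowski--Yao \cite{MY26} and Lee \cite{Lee26}. Richard \cite{Ric18} extended Bamler's argument to non-negative isotropic curvature and other conditions preserved by the flow. Ricci lower bounds are covered by optimal transport \cite{LV09,Stu06}. Lebedeva--Petrunin \cite{LP24} treated all convex conditions that imply a lower bound on the sectional curvature, even under non-collapsed Gromov--Hausdorff convergence. On the other hand, Lohkamp \cite{Loh99} showed that upper bounds on the scalar curvature are lost in $C^0$ limits.

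A general convex condition is not preserved by the flow, implies no Ricci lower bound, and has no known description in terms of distances and volumes. Our main theorem settles the problem for every convex condition that is at least as strong as the one in Gromov's theorem.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $\cC\subset\cA$ be a convex curvature condition with $\inf_{\cC}\scal>-\infty$. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $\cC$ is $C^0$-closed;
\item $\cC$ is not of the form $\{K\in\cA: a\leq\scal(K)\leq b\}$ with $a,b\in\R$.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is Lohkamp's theorem, and for $\cC=\{\scal\geq a\}$ we quote Gromov's theorem. Our contribution is (ii)$\Rightarrow$(i) for the remaining sets. To our knowledge, it is new already for lower bounds on the bi-Ricci curvature, or on the sum of the two smallest Ricci eigenvalues, in general dimension. Further examples are given in Corollary \ref{cor:lower}.

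As in \cite{LL26}, we smooth the metrics by \eqref{eqn:RDF} and test a curvature quantity against a solution of a conjugate heat equation. Our quantity is a convex function $F(\Rm)$ that is negative on $\cC$. The difficulty is that the reaction term $DF(Q(\Rm))$ has no sign. In \cite{LL26} the Morrey-type condition makes quadratic terms integrable in time, whereas here we only know $|\Rm|\leq C\e/t$. We recover the missing gain from the Bianchi identity. The reaction term matters only where $F$ nearly vanishes and $\Rm$ points in a nearly constant direction. There the curvature is modelled on a superposition of plane waves with positive total amplitude, and the Harnack inequality forces the frequencies of these waves to spread out. An algebraic argument then shows that the reaction term is negative on average.

The use of the heat flow and of positivity to exploit a differential constraint is inspired by Stolyarov's work on $L^1$ estimates \cite{Sto22}. The frequency measure in Lemma \ref{lem:linear} is a variant of the microlocal defect measures of Tartar \cite{Tar90} and G\'erard \cite{Ger91}.

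The paper is organized as follows. Section \ref{sec:apriori} contains the a priori estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:applications} gives the applications.

\section{a-priori estimates}\label{sec:apriori}

From now on, $h$ is the Euclidean metric on $\R^n$ or on a flat torus $\T$, and $\partial$ denotes coordinate derivatives. Functions on $\T$ are identified with periodic functions on $\R^n$. Constants $C$ may change from line to line, and in this section they depend only on $n$ and on the function $F$ of Lemma \ref{lem:F}.

We use the orthogonal decomposition $\cA=\R I\oplus\cZ\oplus\cW$. Here $I$ is the curvature tensor of the unit sphere, $\cW$ is the space of Weyl tensors, and $\cZ$ consists of the Kulkarni--Nomizu products $B\owedge h$ with $\tr B=0$. For orthonormal $u,v$ we put $E_{uv}=(u\wedge v)\otimes(u\wedge v)$, normalized so that the plane spanned by $u,v$ has sectional curvature one. This is the curvature tensor of $S^2\times\R^{n-2}$, and $\Ric(E_{uv})$ is the orthogonal projection onto that plane. We write $E$ for any tensor of this form.

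\subsection{Smoothing}

The following is the theorem of Koch--Lamm \cite{KL12}, applied to periodic metrics; see also \cite{Sim02,Bam16}.

\begin{theorem}\label{thm:flow}
There are $\e_0(n),C_k(n)>0$ with the following property. If $g_0$ is a smooth metric on $\T$ with $|g_0-h|\leq\e\leq\e_0$, then \eqref{eqn:RDF} has a smooth solution on $\T\times[0,\infty)$ with $g(0)=g_0$ and
\begin{equation}\label{eqn:flow-est}
|\partial^k(g(t)-h)|\leq C_k\,\e\, t^{-k/2}\qquad\text{for all }k\geq0.
\end{equation}
Any two such solutions satisfy $\sup|g(t)-g'(t)|\leq C_0\sup|g_0-g_0'|$.
\end{theorem}

Given such a solution, let $K(x,t)\in\cA$ be the curvature tensor of $g(t)$ in the orthonormal frame $g^{-1/2}\partial_i$. Then $|\partial^kK|\leq C(k)\e t^{-1-k/2}$. In the gauge \eqref{eqn:RDF}, the heat operator on functions is $\Box=\partial_t-g^{ij}\partial_i\partial_j$. Hence, for a smooth $O(n)$-invariant function $\Phi$ on $\cA$,
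\begin{equation}\label{eqn:evol}
\Box\,\Phi(K)=D\Phi(K)\big(Q(K)\big)-\sum_kD^2\Phi(K)(\nabla_kK,\nabla_kK),
\end{equation}
where $\nabla_kK$ are the frame components of the covariant derivative.

\subsection{The pinching function}

Let $\cC$ be a convex curvature condition with $\inf_\cC\scal>-\infty$. Its recession cone $\cK=\{K:\cC+K\subset\cC\}$ is a closed convex invariant cone on which $\scal\geq0$. Put
\[
\cN=\cK\cap\{\scal=0\}.
\]
If $K\in\cN$, then the average of the orbit of $K$ is zero. So zero lies in the relative interior of the convex hull of this orbit, and $-K\in\cN$. Thus $\cN$ is an invariant subspace of $\cZ\oplus\cW$, and $\cC+\cN=\cC$.

If $\cN=\cZ\oplus\cW$, then $\cC$ is a condition on the scalar curvature alone. \emph{In the rest of this section we exclude this case.} The representations $\cZ$ and $\cW$ of $O(n)$ are irreducible and inequivalent for $n\geq4$, and $\cW=0$ for $n=3$. Therefore either $\cN=0$, or $n\geq4$ and $\cN\in\{\cW,\cZ\}$. Let $\Pi$ be the orthogonal projection onto $\cN^\perp$, and set
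\[
G(K)=\big(1+|\Pi K|^2\big)^{1/2}.
\]

\begin{lemma}\label{lem:F}
Let $K_0\in\cA\setminus\cC$. There are $\eta>0$ and a smooth $O(n)$-invariant function $F=F\circ\Pi$ on $\cA$ with bounded gradient such that:
\begin{enumerate}[(a)]
\item $F(K_0)>0$, and $F\leq-\eta G$ on a uniform neighborhood of $\cC$;
\item $F-\eta G$ is convex;
\item $N^{-1}F(N\,\cdot)$ converges locally uniformly, as $N\to\infty$, to a function $F_\infty$ with $F_\infty(I)\neq0$ and $F_\infty(E)\neq0$;
\item at every point $\Theta$ of the compact set
\[
\Sigma=\{\Theta\in\cN^\perp:|\Theta|=1,\ F_\infty(\Theta)=0\},
\]
the function $F_\infty$ is differentiable and $\scal(\Theta)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cC'$ be the closed neighborhood of $\cC$ of radius $\frac12\dist(K_0,\cC)$. Its recession cone is again $\cK$. Fix $b$ with $\scal+b\geq1$ on $\cC'$. There is $A>0$ such that
\[
G\leq A(\scal+b)\quad\text{on }\cC'.
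\]
Otherwise there are $K_j\in\cC'\cap\cN^\perp$ with $|K_j|\to\infty$ and $\scal(K_j)/|K_j|\to0$. A subsequence of $K_j/|K_j|$ then converges to a unit vector in $\cN\cap\cN^\perp$, which is absurd. It follows also that $|\Pi K|\leq A\scal(K)$ on $\cK$.

The function $d=\dist(\cdot,\cC')$ is convex, $1$-Lipschitz and invariant, and $d=d\circ\Pi$. Choose $\tau>0$ with $\tau(\scal(K_0)+b)<d(K_0)$, and let $0<\eta\leq\tau/(3A)$. Let $\tilde d$ be a mollification of $d$ by a radial kernel, so fine that $d\leq\tilde d\leq d+\eta$. Define
\[
F=\tilde d+\eta G-\tau(\scal+b).
\]
Then $F(K_0)>0$, and on $\cC'$ we have $F\leq\eta+\eta G-3\eta G\leq-\eta G$. This gives (a), and (b) is clear. The limit in (c) is
\[
F_\infty(K)=\dist(K,\cK)+\eta|\Pi K|-\tau\scal(K).
\]
Since $\Pi I$ and $\Pi E$ are non-zero, (c) holds after avoiding at most two values of $\eta$. If $\Theta\in\Sigma$, then $\tau\scal(\Theta)\geq\eta$. Moreover $\Theta\notin\cK$, because $F_\infty\leq-2\eta|\Pi\,\cdot|$ on $\cK$. The distance to a closed convex set is $C^1$ outside that set, so (d) follows.
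\end{proof}

We fix $F$ and write $\ell_\Theta=DF_\infty(\Theta)$ for $\Theta\in\Sigma$. This linear form depends continuously on $\Theta$ and vanishes on $\R\Theta\oplus\cN$. Since $F_\infty-\eta|\Pi\,\cdot|$ is convex and homogeneous of degree one,
\begin{equation}\label{eqn:subgrad}
\ell_\Theta(K)\leq F_\infty(K)-\eta\big(|\Pi K|-\langle\Theta,K\rangle\big)\leq F_\infty(K)\qquad\text{for all }K\in\cA.
\end{equation}

\subsection{Plane waves}

For a unit vector $\xi$, we call $K\in\cA$ a \emph{plane wave in direction $\xi$} if it satisfies the symbol of the second Bianchi identity,
\[
(\xi\wedge K)_{mijkl}:=\xi_mK_{ijkl}+\xi_iK_{jmkl}+\xi_jK_{mikl}=0.
\]
This means that $K(u,v,\cdot,\cdot)=0$ for all $u,v\perp\xi$. Let $A=K(\cdot,\xi,\cdot,\xi)$, and let $e_1,\dots,e_{n-1}$ be an orthonormal eigenbasis of $A$ on $\xi^\perp$, with eigenvalues $a_i$. Writing $i$ for $e_i$ in subscripts, we get from \eqref{eqn:Q} that
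\begin{equation}\label{eqn:wave}
K=\sum_ia_iE_{i\xi},\qquad Q(K)=2\sum_ia_i^2E_{i\xi}+2\sum_{i<j}a_ia_jE_{ij}.
\end{equation}
With $a=\sum_ia_i=\frac12\scal(K)$, this gives $\Ric(K)=A+a\,\xi\otimes\xi$ and
\begin{equation}\label{eqn:wave-ric}
\Ric(Q(K))=2a\Ric(K)+2\big(|\Ric(K)|^2-2a^2\big)\,\xi\otimes\xi.
\end{equation}

\emph{No non-zero plane wave lies in $\cN$.} For $\cN=\cW$ this is clear from the formula for $\Ric(K)$. Suppose that $n\geq4$ and $K=B\owedge h$ with $\tr B=0$. Then $B_{ii}+B_{jj}=0$ for $i\neq j$, so all $B_{ii}$ vanish. Hence $B(\xi,\xi)=0$ and $a_i=B_{ii}+B(\xi,\xi)=0$.

So for given $\Theta$ and $\xi$, there is at most one plane wave $K_\xi$ in direction $\xi$ with $\Pi K_\xi=\Theta$. The next lemma replaces the invariance of $\cC$ under $\dot K=Q(K)$.

\begin{lemma}\label{lem:algebra}
Let $\Theta\in\Sigma$ and let $\mathfrak m$ be a probability measure on $S^{n-1}$ such that:
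\begin{enumerate}[(i)]
\item $K_\xi$ exists for every $\xi\in\supp\mathfrak m$;
\item $\int\langle\xi,e\rangle^2\,d\mathfrak m(\xi)\leq\frac12$ for every unit vector $e$.
\end{enumerate}
Then $\int\ell_\Theta(Q(K_\xi))\,d\mathfrak m(\xi)<0$.
\end{lemma}

\begin{proof}
By (ii), every $\xi\in\supp\mathfrak m$ is linearly independent of some $\xi'\in\supp\mathfrak m$. By Lemma \ref{lem:F}(c) and (d), $\Theta$ is not a multiple of $I$ or of any $\Pi E$.

\smallskip
\noindent\emph{Case 1: $\cN=0$.} Here $\Theta=K_\xi=K_{\xi'}$. Each $2$-form $\Theta(\cdot,\cdot,z,z')$ is divisible by $\xi$ and by $\xi'$, so it is a multiple of $\xi\wedge\xi'$. By the pair symmetry, $\Theta$ is a multiple of some $E$. So this case does not occur.

\smallskip
\noindent\emph{Case 2: $\cN=\cW$.} Put $\theta=\Ric(\Theta)$ and $a=\frac12\tr\theta>0$. Every $\xi\in\supp\mathfrak m$ satisfies $\theta\xi=a\xi$. Thus $\theta$ equals $a$ times the identity on a $2$-plane, and its restriction $\theta'$ to the orthogonal complement is trace-free. We have $\theta'\neq0$, since otherwise $\Theta=a\Pi E$. Averaging $\Theta$ over the orthogonal group of this complement gives $a\Pi E$. By convexity $F_\infty(E)\leq0$, and hence $F_\infty(E)<0$.

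By (ii), the matrix $2\int\xi\otimes\xi\,d\mathfrak m$ has trace $2$ and eigenvalues in $[0,1]$. It is therefore a convex combination of orthogonal projections of rank two. So it equals $\Ric(\bar E)$ for a convex combination $\bar E$ of tensors $E_{uv}$. Since $|\theta|^2-2a^2=|\theta'|^2$, formula \eqref{eqn:wave-ric} gives
\[
\int\Pi Q(K_\xi)\,d\mathfrak m=2a\Theta+|\theta'|^2\,\Pi\bar E.
\]
By \eqref{eqn:subgrad}, the value of $\ell_\Theta$ on this tensor is at most $|\theta'|^2F_\infty(E)<0$.

\smallskip
\noindent\emph{Case 3: $\cN=\cZ$.} We show that $\ell_\Theta(Q(K_\xi))<0$ for each $\xi\in\supp\mathfrak m$. Write $K_\xi$ as in \eqref{eqn:wave}.

Suppose first that $n\geq5$. We have $K_\xi-K_{\xi'}=B\owedge h$ for a symmetric endomorphism $B$. Let $U=\{\xi,\xi'\}^\perp$, so that $\dim U\geq3$. Inserting $u,v\in U$ into the first two slots gives
\[
Bu\wedge v+u\wedge Bv=0.
\]
Wedging with $u$ shows that $Bu\in\operatorname{span}(u,v)$ for every $v\in U$ independent of $u$. So $B$ acts on $U$ as a scalar, and the displayed identity shows that this scalar is zero. In particular $B(U^\perp)\subset U^\perp$.

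Now take a unit vector $x\in U^\perp$ with $x\perp\xi'$, and note that $\langle x,\xi\rangle\neq0$. Inserting $x$ and $u\in U$ gives
\[
\langle x,\xi\rangle\,\xi\wedge Au=Bx\wedge u.
\]
Wedging with $\xi$ shows that $Bx$ is a multiple of $\xi$. Hence $A$ acts on $U$ as a scalar $\beta$, and we may assume $a_2=\dots=a_{n-1}=\beta$. We have $\beta\neq0$, since otherwise $\Theta$ is a multiple of $\Pi E$. Comparing coefficients in \eqref{eqn:wave}, we find
\[
Q(K_\xi)-2a_1K_\xi=B'\owedge h,
\]
where $B'$ is diagonal, with eigenvalue $\beta^2$ on $U$, eigenvalue $2a_1\beta-\beta^2$ on $e_1$, and eigenvalue $\beta^2-2a_1\beta$ on $\xi$. Therefore
\[
\Pi Q(K_\xi)=2a_1\Theta+\tfrac{2(n-2)}{n}\beta^2I.
\]
The average of $\Theta$ over $O(n)$ is a positive multiple of $I$. So $F_\infty(I)\leq 0$, and hence $F_\infty(I)<0$. The claim follows from \eqref{eqn:subgrad}.

Suppose next that $n=4$. Below, $\{i,j,k\}=\{1,2,3\}$. Since $E_{ij}-E_{k\xi}\in\cZ$, we have
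\[
\Pi Q(K_\xi)=2\sum_kq_k\,\Pi E_{k\xi},\qquad q_k=a_k^2+a_ia_j.
\]
Let $\Theta_k$ be the image of $\Theta$ under the reflection that exchanges $e_i$ and $e_j$. The elementary identity
\[
a\,q_k=(q_1+q_2+q_3)\,a_k+a_i^2(a_j-a_k)+a_j^2(a_i-a_k)
\]
shows that
\[
a\,\Pi Q(K_\xi)=2(q_1+q_2+q_3)\,\Theta+2\sum_ka_k^2\,(\Theta_k-\Theta).
\]
Here $a>0$ and $\Theta_k\in\Sigma$. By \eqref{eqn:subgrad} we have $\ell_\Theta(\Theta_k)\leq0$, with equality only if $\Theta_k=\Theta$, that is, only if $a_i=a_j$. So $\ell_\Theta(Q(K_\xi))<0$ unless, for each $k$, either $a_k=0$ or $a_i=a_j$. In that event all the $a_k$ are equal or two of them vanish. Then $\Theta$ is a multiple of $I$ or of $\Pi E$, which is excluded.
\end{proof}

\subsection{The linearized flow}

Let $\HH=\R^n\times(0,\infty)$. Integrals over $\HH$ are taken with respect to $dx\,dt$, and we put $\|f\|=\int_\HH t^{-1}|f|$.

We recall that every non-negative solution $\rho$ of the heat equation on $\HH$ is the convolution of the heat kernel with a non-negative measure \cite{Aro68}. So either $\rho\equiv0$ or $\rho>0$. In the second case $\log\rho+|x|^2/(4t)$ is convex in $x$, which is the matrix Harnack inequality \cite{Ham93}. For a unit vector $e$ it can be written as
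\begin{equation}\label{eqn:harnack}
2t(\partial_e\rho)^2\leq\tfrac12\rho^2+\tfrac t2\,\partial_e^2(\rho^2).
\end{equation}

Fix $C_*$ such that $|DF(K')(Q(K))|\leq C_*|K|^2$ for all $K,K'\in\cA$. A \emph{model} is a smooth map $K:\HH\to\cA$ that satisfies
\[
\partial_tK=\Delta K,\qquad \partial_mK_{ijkl}+\partial_iK_{jmkl}+\partial_jK_{mikl}=0,
\]
and is of one of the following two types:
\begin{enumerate}[(I)]
\item $\Pi K\equiv0$. In this case we put $q=C_*|K|^2$.
\item $\Pi K=\rho\,\Theta$ for a function $\rho>0$ and a constant $\Theta\in\Sigma$. In this case we put $q=\ell_\Theta(Q(K))$.
\end{enumerate}

\begin{lemma}\label{lem:linear}
There are $c>0$, a non-zero function $0\leq\phi\in C_c^\infty(\HH)$ and a continuous function $\psi>0$ on $\HH$ with $\|\psi\|\leq c\|\phi\|$, such that every model with $\int_\HH\phi|K|^2=1$ satisfies
\begin{equation}\label{eqn:linear}
\int_\HH\phi\,\big(q+2c|K|^2\big)<\int_\HH\psi\,|K|^2 .
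\end{equation}
\end{lemma}

\begin{proof}
For $\chi\in C_c^\infty(\HH)$, let
\[
\mathbf e(\chi)=t\big(|\chi\,\partial_t\chi|+|\partial\chi|^2+|\chi\,\partial^2\chi|\big).
\]
Take $\chi=\chi'(L^{-1}\log t)\,\chi''(e^{-L}x)$, where $\chi'\in C_c^\infty(-1,1)$ and $\chi''\in C_c^\infty(\R^n)$ are fixed non-zero functions. Then $\|\mathbf e(\chi)\|\leq CL^{-1}\|\chi^2\|$ for large $L$. So for each $j$ we can find $\chi_j$ and a continuous $\psi_j>0$ such that, with $\phi_j=\chi_j^2$,
\[
\psi_j\geq j\,\mathbf e(\chi_j),\qquad\|\psi_j\|\leq j^{-1}\|\phi_j\|.
\]
We claim that $(c,\phi,\psi)=(j^{-1},\phi_j,\psi_j)$ works for some $j$. If not, there are models $K_j$ with
\begin{equation}\label{eqn:contra}
\int\phi_j|K_j|^2=1,\qquad\int\mathbf e(\chi_j)|K_j|^2\leq \frac Cj,\qquad\int\phi_jq_j\geq-\frac2j.
\end{equation}

Let $p$ be a quadratic form on $\cA$. The heat equation gives
\[
(\partial_t-\Delta)\big(t\,p(K_j)\big)=p(K_j)-2t\sum_kp(\partial_kK_j).
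\]
For each $k$, integration by parts gives
\begin{equation}\label{eqn:IMS}
\int2t\,p(\partial_k(\chi_jK_j))=\int2t\,\phi_j\,p(\partial_kK_j)-\int2t\,\chi_j(\partial_k^2\chi_j)\,p(K_j).
\end{equation}
Multiplying the first identity by $\phi_j$ and using \eqref{eqn:contra}, we obtain
\begin{equation}\label{eqn:virial}
\int\phi_j\,p(K_j)=\int2t\sum_kp\big(\partial_k(\chi_jK_j)\big)+O(|p|/j).
\end{equation}

Let $v_j'+iv_j''$ be the unitary Fourier transform of $\chi_jK_j$ in $x$, with $v_j',v_j''$ taking values in $\cA$. On the compact space $X=S^{n-1}\times\{K\in\cA:|K|=1\}$, define a measure $\mathfrak M_j$ by
\[
\int_Xf\,d\mathfrak M_j=\sum_{v\in\{v_j',v_j''\}}\int_0^\infty\!\!\int_{\R^n}2t\,|\xi|^2|v|^2\,f\Big(\frac{\xi}{|\xi|},\frac v{|v|}\Big)\,d\xi\,dt.
\]
By Plancherel's theorem, the integral on the right of \eqref{eqn:virial} equals $\int_Xp(K)\,d\mathfrak M_j$. So a subsequence of $\mathfrak M_j$ converges weakly to a probability measure $\mathfrak M$. By the Bianchi identity,
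\[
\int_X|\xi\wedge K|^2\,d\mathfrak M_j=\int2t\,|d\chi_j\wedge K_j|^2\to0.
\]
Thus $\supp\mathfrak M$ consists of pairs $(\xi,K)$ in which $K$ is a plane wave in direction $\xi$.

If infinitely many $K_j$ along the subsequence are of type (I), then $\Pi K=0$ on $\supp\mathfrak M$. This is impossible, since no non-zero plane wave lies in $\cN$. So we may assume that $\Pi K_j=\rho_j\Theta_j$ with $\Theta_j\to\Theta\in\Sigma$. On $\supp\mathfrak M$ we then have $\Pi K=\lambda\Theta$ with $\lambda\neq0$, that is, $K=\lambda K_\xi$.

Let $\mathfrak m$ be the push-forward of $|\Pi K|^2\,\mathfrak M$ to $S^{n-1}$. By \eqref{eqn:virial}, its mass is $m=\lim\int\phi_j\rho_j^2$, and $m>0$. For a unit vector $e$, we use \eqref{eqn:IMS} in the direction $e$, then \eqref{eqn:harnack} and \eqref{eqn:contra}, to get
\[
\int\langle\xi,e\rangle^2d\mathfrak m=\lim_j\int2t\big(\partial_e(\chi_j\rho_j)\big)^2=\lim_j\int2t\,\phi_j(\partial_e\rho_j)^2\leq\frac m2.
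\]
So Lemma \ref{lem:algebra} applies to $\mathfrak m/m$. Together with \eqref{eqn:virial}, it yields
\[
\lim_j\int\phi_jq_j=\int_X\ell_\Theta(Q(K))\,d\mathfrak M=\int\ell_\Theta(Q(K_\xi))\,d\mathfrak m<0.
\]
This contradicts \eqref{eqn:contra}.
\end{proof}

\subsection{The space-time estimate}

We now transfer Lemma \ref{lem:linear} to the non-linear flow. Along a solution from Theorem \ref{thm:flow}, we abbreviate $F=F(K)$, $G=G(K)$ and $DF(Q)=DF(K)(Q(K))$. With $P=\Pi K$, we set
\[
\cD=\sum_k\Big(|\nabla_kP|^2-G^{-2}\langle P,\nabla_kP\rangle^2\Big)\geq0.
\]
Then $\sum_kD^2G(\nabla_kK,\nabla_kK)=\cD/G$. So \eqref{eqn:evol} and Lemma \ref{lem:F}(b) give
\begin{equation}\label{eqn:box}
\Box F\leq DF(Q)-\eta\,\cD/G,\qquad\Box G\leq C|K|^2.
\end{equation}

\begin{proposition}\label{prop:main}
There are $c>0$ and $\Lambda\geq4$, depending only on $F$, with the following property. Let $T\in(0,1]$ and suppose that:
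\begin{enumerate}[(i)]
\item $g(t)$ is a solution on a flat torus $\T$ as in Theorem \ref{thm:flow}, with $\e\leq\Lambda^{-1}$;
\item $\zeta=\zeta_0^8$, where $\zeta_0:\T\to[0,1]$ is smooth and $T^{1/4}|\partial\zeta_0|\leq\Lambda^{-1}$;
\item $w>0$ is continuous on $\T\times[0,T]$, and
\[
|\log w(x,t)-\log w(y,s)|\leq\Lambda^{-1}
\]
whenever $|x-y|^2\leq t$ and $0<t/2\leq s\leq t\leq T$.
\end{enumerate}
Let $B$ be the supremum of $|K|$ on $\T\times[T/\Lambda,T]$. Then
\begin{equation}\label{eqn:garding}
\iint\big(DF(Q)+c|K|^2\big)\zeta w\leq\Lambda\iint\big(F^2+t\cD\big)\zeta w+\Lambda(1+B^2)\iint w,
\end{equation}
where the integrals are over $\T\times(0,T)$ with respect to $dx\,dt$.
\end{proposition}

\begin{proof}
Let $c,\phi,\psi$ be as in Lemma \ref{lem:linear}. Suppose that \eqref{eqn:garding} fails with $\Lambda=j$ for every large integer $j$. We suppress the dependence of the data on $j$, and write $W=\zeta w$. All integrands are lifted to $\R^n$ and extended by zero for $t>T$.

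\smallskip
\noindent\emph{Step 1: selecting a point and a scale.} Put $\phi_{y,r}(x,t)=\phi((x-y)/r,t/r^2)$, and define $\psi_{y,r}$ in the same way. For an integrable function $f$ on $\T\times(0,\infty)$, Fubini's theorem gives
\[
\int_0^\infty\!\!\int_\T\Big(\int_\HH\phi_{y,r}f\Big)\frac{dy\,dr}{r^{n+1}}=\frac{\|\phi\|}2\int_{\T\times(0,\infty)}f,
\]
and likewise for $\psi$. Since $\|\psi\|\leq c\|\phi\|$ and \eqref{eqn:garding} fails, there is a pair $(y,r)$ with
\begin{multline}\label{eqn:tile}
\int_\HH\phi_{y,r}\big(DF(Q)+2c|K|^2\big)W\\
>\int_\HH\psi_{y,r}\Big(|K|^2W+\frac jc\big(F^2+t\cD\big)W+\frac jc(1+B^2)\,w\Big).
\end{multline}
We have $\phi\leq C\psi$ and $|DF(Q)|\leq C_*|K|^2$. Hence there is a point $(x_j,t_j)\in\supp\phi_{y,r}$ with $t_j\leq T$ at which
\[
|K|^2\zeta\geq C^{-1}j(1+B^2).
\]
For large $j$ this has two consequences. First, $|K|>B$ at this point, so $t_j<T/j$. Since $t_j$ is comparable to $r^2$, we get $T/r^2\to\infty$. Second, $|K|\leq1/t$ by (i), so $\zeta_0(x_j)\geq t_j^{1/4}$. By (ii), we have $r|\partial\zeta_0|\leq Cj^{-1}\zeta_0(x_j)$ everywhere. Together with (iii), this shows that
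\[
\frac{W(y+rx,r^2t)}{W(x_j,t_j)}\to1\qquad\text{locally uniformly on }\HH.
\]

\smallskip
\noindent\emph{Step 2: passing to the limit.} Define
\[
K_j(x,t)=N_j^{-1}K(y+rx,r^2t),
\]
where $N_j>0$ is chosen so that $\int_\HH\phi|K_j|^2=1$. Change variables in \eqref{eqn:tile} and divide by $r^{n+2}N_j^2W(x_j,t_j)$. The left side is then bounded. Since $\psi>0$ and $w\geq W$, it follows that $N_j\to\infty$, and that for every compact $\Omega\subset\HH$,
\begin{equation}\label{eqn:defect}
\sup_j\int_\Omega|K_j|^2<\infty,\qquad N_j^{-2}\int_\Omega\big(F^2+t\cD\big)(y+rx,r^2t)\,dx\,dt\to0.
\end{equation}

We regard the evolution equation of the curvature and the second Bianchi identity as linear equations for $K$, whose coefficients involve $g$ and its derivatives. By \eqref{eqn:flow-est} with $\e\leq1/j$, the rescaled coefficients converge smoothly on compact subsets of $\HH$ to those of the Euclidean heat equation and Bianchi identity. By interior parabolic estimates, a subsequence of $K_j$ converges in $C^\infty_{\rm loc}(\HH)$ to a solution $K_\infty$ of these two equations. It satisfies $\int_\HH\phi|K_\infty|^2=1$.

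\smallskip
\noindent\emph{Step 3: the limit is a model.} Put $P_\infty=\Pi K_\infty$. By \eqref{eqn:defect} and Lemma \ref{lem:F}(c), we have $F_\infty(P_\infty)\equiv0$. So $s=\scal(K_\infty)$ is positive wherever $P_\infty\neq0$, by Lemma \ref{lem:F}(d), and it vanishes elsewhere. Since $s$ solves the heat equation, either $P_\infty\equiv0$ or $s>0$ on all of $\HH$. In the first case $K_\infty$ is a model of type (I).

In the second case, we use that
\[
\cD\geq|P|^2\,\big|\nabla(P/|P|)\big|^2\qquad\text{where }P\neq0.
\]
By \eqref{eqn:defect}, the direction of $P_\infty$ does not depend on $x$. So $P_\infty/s$ depends only on $t$. As both $P_\infty$ and $s$ solve the heat equation, $P_\infty/s$ is constant. Thus $K_\infty$ is a model of type (II), with some $\Theta\in\Sigma$. The convex functions $N_j^{-1}F(N_j\,\cdot)$ converge to $F_\infty$, which is differentiable at each value of $K_\infty$. Hence their gradients converge there, and $DF(N_jK_j)\to\ell_\Theta$ pointwise and boundedly.

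In both cases, letting $j\to\infty$ in the rescaled inequality \eqref{eqn:tile} gives
\[
\int_\HH\phi\,\big(q+2c|K_\infty|^2\big)\geq\int_\HH\psi\,|K_\infty|^2.
\]
This contradicts Lemma \ref{lem:linear}.
\end{proof}

\subsection{The conjugate heat equation}

Let $\Lambda$ be as in Proposition \ref{prop:main}. We will use the solution $w$ of the backward problem
\begin{equation}\label{eqn:conj}
\begin{cases}
-\partial_tw=\partial_i\partial_j(g^{ij}w)+\Lambda Fw&\text{on }\T\times[0,T],\\
w(\cdot,T)=1.
\end{cases}
\end{equation}
Without the last term, this is the conjugate heat equation used in \cite{LL26}, written for a density with respect to $dx$. The potential $\Lambda F$ is there to absorb the term $\Lambda F^2$ in \eqref{eqn:garding}. The solution is smooth and positive by the linear theory.

\begin{lemma}\label{lem:weight}
If $\e$ and $T$ are sufficiently small, depending only on $F$, then $w$ satisfies assumption (iii) of Proposition \ref{prop:main}, and
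\[
|\partial\log w|\leq t^{-1/2},\qquad w\leq2(T/t)^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $f=\log w$ satisfies
\begin{equation}\label{eqn:log}
-\partial_tf=g^{ij}(\partial_i\partial_jf+\partial_if\,\partial_jf)+b^i\partial_if+V,
\end{equation}
where $b^i=2\partial_jg^{ij}$ and $V=\partial_i\partial_jg^{ij}+\Lambda F$. By \eqref{eqn:flow-est} and the bound on $DF$, there is $\sigma\leq C\Lambda\e$ such that
\[
t^{1/2}(|\partial g|+|b|)+t|\partial b|+t^{3/2}|\partial V|\leq\sigma,\qquad|V|\leq\sigma t^{-1}+C\Lambda.
\]
We may assume $0<\sigma\leq1$. Let $v=|\partial f|^2$. Differentiate \eqref{eqn:log}, and absorb the term $\partial g*\partial^2f*\partial f$ into $-2g^{ij}\partial_i\partial_kf\,\partial_j\partial_kf$. At a spatial maximum of $v$ we obtain
\[
-\partial_tv\leq C\sigma\big(t^{-1/2}v^{3/2}+t^{-1}v+t^{-3/2}v^{1/2}\big).
\]
Recall that $v=0$ at time $T$. If $\max_\T tv$ attains the value $\sigma$, consider the largest time at which it does. At a maximum point at that time we have $\partial_t(tv)\leq0$, and so
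\[
\sigma t^{-2}\leq-\partial_tv\leq C\sigma^{3/2}t^{-2}.
\]
This is false for small $\sigma$. Hence $|\partial f|\leq(\sigma/t)^{1/2}$.

Next fix $(x,t)$. Let $\beta\geq0$ be a smooth function supported in $B(x,\sqrt t)\subset\R^n$, with $\int\beta=1$ and $\int|\partial\beta|\leq Ct^{-1/2}$. Multiply \eqref{eqn:log} by $\beta$ and integrate the second order term by parts. For $s\in[t/2,t]$ this gives
\[
\Big|\frac d{ds}\int f(\cdot,s)\,\beta\Big|\leq C\sigma^{1/2}t^{-1}+C\Lambda.
\]
So the oscillation in assumption (iii) is at most $C(\sigma^{1/2}+\Lambda T)$, which is less than $\Lambda^{-1}$ for small $\e$ and $T$. Iterating (iii) from time $T$ and using $\Lambda\geq4$, we get the upper bound on $w$.
\end{proof}

\section{$C^0$-closedness}\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. We first dispose of the conditions that involve only the scalar curvature.

\begin{proof}[Proof of Theorem \ref{thm:main} when $\cN=\cZ\oplus\cW$]
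In this case $\cC=\{\scal\in J\}$, where $J=[a,\infty)$ or $J=[a,b]$. Conversely, every set of this form has $\cN=\cZ\oplus\cW$.

Gromov's theorem \cite{Gro14,Bam16} states that if smooth metrics with $\scal\geq a'$ converge locally uniformly to a smooth metric, then the limit has $\scal\geq a'$. Applying it locally with every $a'<a$, we see that $\cC$ is $C^0$-closed when $J=[a,\infty)$.

Lohkamp's theorem \cite[Theorem 1]{Loh99} implies that a smooth metric with $\scal>b$ on a closed manifold of dimension $n\geq3$ is the uniform limit of smooth metrics $g_i$ with $b-i^{-1}\leq\scal(g_i)\leq b$. Applying it to a small round sphere, we see that $\cC$ is not $C^0$-closed when $J=[a,b]$.
\end{proof}

It remains to show that $\cC$ is $C^0$-closed in all other cases.

\begin{proof}[Proof of Theorem \ref{thm:main} when $\cN\neq\cZ\oplus\cW$]
Let $g_i\to g$ and $\dist(\Rm(g_i),\cC)\to0$ locally uniformly. Suppose that $K_0=\Rm(g)(x_0)\notin\cC$ at some point $x_0$. Let $F,\eta$ be given by Lemma \ref{lem:F}, and let $c,\Lambda$ be given by Proposition \ref{prop:main}. Fix $\e>0$ and $T_0\in(0,1]$ so small that Theorem \ref{thm:flow}, Lemma \ref{lem:weight} and assumption (i) of Proposition \ref{prop:main} apply for all $T\leq T_0$. Since $tG\leq t+C\e$, we may also arrange that
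\begin{equation}\label{eqn:small}
tG\leq\eta/\Lambda\qquad\text{for }t\leq T_0
\end{equation}
along every such flow.

\smallskip
\noindent\emph{Step 1: localization.} Choose coordinates centered at $x_0$ in which $g(x_0)=h$. Choose $r_0$ so that $|g-h|\leq\e/2$ and $F(\Rm(g))>0$ on the closed coordinate ball $\overline{B(3r_0)}$. Let $\chi$ be a cut-off function that is supported in $B(3r_0)$ and equal to $1$ on $B(2r_0)$. Then
\[
\bar g=h+\chi(g-h),\qquad\bar g_i=h+\chi(g_i-h)
\]
define smooth metrics on $\T=\R^n/(8r_0\mathbb Z)^n$, which are $\e$-close to $h$ for large $i$. Let $\bar g(t)$ and $\bar g_i(t)$ be the solutions given by Theorem \ref{thm:flow}. By the two estimates in that theorem, $\bar g_i(t)\to\bar g(t)$ smoothly on compact subsets of $\T\times(0,\infty)$.

Fix a non-zero smooth function $\zeta_0:\T\to[0,1]$ supported in $B(r_0)$, and put $\zeta=\zeta_0^8$. Let $T\leq T_0$ be so small that assumption (ii) of Proposition \ref{prop:main} holds. Then take $i$ so large that
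\begin{align}
&F(\Rm(\bar g_i))\leq-\eta\,G(\Rm(\bar g_i))\quad\text{on }\supp\zeta,\label{eqn:initial}\\
&\sup_{\T\times[T/\Lambda,T]}|\Rm(\bar g_i(t))|\leq1+\sup_{\T\times[0,1]}|\Rm(\bar g(t))|.\label{eqn:top}
\end{align}
The first inequality holds for large $i$ by Lemma \ref{lem:F}(a). In what follows, $K$, $F$, $G$ and the solution $w$ of \eqref{eqn:conj} refer to the flow $\bar g_i(t)$. The constants $C$ may now depend on $\bar g$, $\T$ and $\zeta_0$, but not on $i$ or $T$.

\smallskip
\noindent\emph{Step 2: testing against $\zeta w$.} For a smooth function $u$ on $\T\times[0,T]$, integration by parts and \eqref{eqn:conj} give
\begin{equation}\label{eqn:dual}
\frac d{dt}\int_\T u\,\zeta w=\int_\T(\Box u-\Lambda Fu)\,\zeta w+\int_\T u\,\mathcal E\,w,
\end{equation}
where, with $g^{kl}$ denoting the inverse of $\bar g_i(t)$,
\[
\mathcal E=g^{kl}\partial_k\partial_l\zeta+2\big(\partial_lg^{kl}+g^{kl}\partial_l\log w\big)\partial_k\zeta.
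\]
By Lemma \ref{lem:weight}, $|\mathcal E|\leq C(\zeta_0^6+t^{-1/2}\zeta_0^7)$. Separating the cases $\zeta_0\geq t^{1/4}$ and $\zeta_0<t^{1/4}$, we obtain
\[
|\mathcal E|\leq Ct^{-3/4}\zeta+Ct.
\]
Set
\[
Z(t)=\int_\T G\,\zeta w,\qquad m=\iint|K|^2\zeta w.
\]
These are finite, because $\bar g_i(t)$ is smooth up to $t=0$. We have $|F|\leq CG$ and $tG\leq C$. Hence, for $u=F$ and for $u=G$,
\begin{equation}\label{eqn:error}
\Big|\int_\T u\,\mathcal E\,w\Big|\leq Ct^{-3/4}Z(t)+C\int_\T w.
\end{equation}
Lemma \ref{lem:weight} also gives $\iint w\leq CT$.

We first take $u=G$. By \eqref{eqn:box} and the bound $|FG|\leq C(1+|K|^2)$,
\[
Z'\leq C\int_\T|K|^2\zeta w+C\int_\T w+Ct^{-3/4}Z.
\]
Since $t^{-3/4}$ is integrable, Gronwall's inequality yields
\begin{equation}\label{eqn:Z}
\sup_{[0,T]}Z\leq C\big(Z(0)+m+T\big).
\end{equation}

We next take $u=F$. By \eqref{eqn:box} and \eqref{eqn:small},
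\[
\Box F-\Lambda F^2\leq DF(Q)-\Lambda\big(F^2+t\cD\big).
\]
So Proposition \ref{prop:main} and \eqref{eqn:top} give
\[
\iint(\Box F-\Lambda F^2)\,\zeta w\leq-cm+CT.
\]
Now integrate \eqref{eqn:dual} over $[0,T]$. Using $w(\cdot,T)=1$, together with \eqref{eqn:initial}, \eqref{eqn:error} and \eqref{eqn:Z}, we find
\[
\int_\T F\big(\Rm(\bar g_i(T))\big)\,\zeta\leq-\eta Z(0)-cm+CT+CT^{1/4}\big(Z(0)+m+T\big).
\]
If $T$ is small, independently of $i$, then the right side is at most $CT$.

\smallskip
\noindent\emph{Step 3: conclusion.} Let $i\to\infty$ and then $T\to0$. Since $\bar g(t)$ is smooth up to $t=0$ and $\bar g=g$ on $\supp\zeta$, we obtain
\[
\int F(\Rm(g))\,\zeta\,dx\leq0.
\]
This contradicts the fact that $F(\Rm(g))>0$ on $\supp\zeta$.
\end{proof}

\section{Applications: preserving intermediate curvature lower bounds}\label{sec:applications}

In this section, we apply Theorem \ref{thm:main} to lower bounds that may vary from point to point. No completeness is assumed.

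\begin{proposition}\label{prop:concave}
Let $n\geq3$, and let $\lambda:\cA\to\R$ be concave, $O(n)$-invariant and positively homogeneous of degree one, with $\lambda(I)>0$. Suppose that $\kappa$ is a continuous function on $M^n$ and that $g_i,g$ are smooth metrics such that:
\begin{enumerate}[(i)]
\item $g_i\to g$ in $C^0_{\rm loc}(M)$;
\item $\lambda(\Rm(g_i))\geq\kappa-\e_i$ on $M$, for some constants $\e_i\to0$.
\end{enumerate}
Then $\lambda(\Rm(g))\geq\kappa$ on $M$.
\end{proposition}

\begin{proof}
For $a\in\R$, the set $\cC_a=\{\lambda\geq a\}$ is a convex curvature condition, and it contains all large multiples of $I$. Concavity gives $\lambda(sI)\leq s\lambda(I)$ for every real $s$. Averaging over $O(n)$, we get
\[
\lambda(K)\leq\frac{\lambda(I)}{n(n-1)}\scal(K).
\]
So $\scal$ is bounded below and unbounded above on $\cC_a$. By Theorem \ref{thm:main}, $\cC_a$ is $C^0$-closed. Given $x_0\in M$ and $a<\kappa(x_0)$, we have $\Rm(g_i)\in\cC_a$ on a fixed neighborhood of $x_0$ for all large $i$. Hence $\lambda(\Rm(g)(x_0))\geq a$, and we let $a\to\kappa(x_0)$.
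\end{proof}

\begin{corollary}\label{cor:lower}
In every dimension $n\geq3$, a continuous lower bound on any of the following quantities passes from smooth metrics to a smooth $C^0_{\rm loc}$ limit. The minima are taken over orthonormal frames.
\begin{enumerate}[(a)]
\item The $k$-Ricci curvature, that is, the sum of the $k$ smallest eigenvalues of $\Ric$, for $1\leq k\leq n$.
\item The intermediate Ricci curvature $\min\sum_{j=2}^{k+1}\Rm_{1j1j}$, for $1\leq k\leq n-1$.
\item The $m$-intermediate curvature $\min\sum_{i=1}^m\sum_{j=i+1}^n\Rm_{ijij}$ of \cite{BHJ24}, for $1\leq m\leq n-1$. For $m=2$ this is the bi-Ricci curvature.
\item The $p$-curvature $\min\sum_{i,j>p}\Rm_{ijij}$, for $0\leq p\leq n-2$.
\item The sum of the $k$ smallest eigenvalues of the curvature operator, for $1\leq k\leq\binom n2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each quantity is a minimum of linear functions on $\cA$, is $O(n)$-invariant, and is positive at $I$. So Proposition \ref{prop:concave} applies.
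\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not address sets on which $\scal$ is unbounded from below. The sign of $\scal$ is essential in Cases 2 and 3 of Lemma \ref{lem:algebra}. It is not essential in Case 1, which in dimension three would include upper bounds on the Ricci curvature. Such an extension appears to be at odds with the $C^0$-density of metrics of negative Ricci curvature, for which \cite{Loh95} is often quoted. We have not examined the construction in \cite{Loh95}, and we make no claim about one-sided upper Ricci bounds. No result of this work relies on \cite{Loh95}.
\end{remark}

\end{document}
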